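# The Nerves of Steel conjecture for commutative ring spectra and for tensor-triangulated categories of moderate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homological spectrum of a rigid tensor-triangulated category equals its Balmer spectrum under a moderate growth condition, in every characteristic. The condition holds for perfect modules over any $\mathbb E_\infty$-ring, so the monogenic Nerves of Steel conjecture is true at all heights. For categories of moderate growth, a functor is surjective on spectra if and only if it detects tensor-nilpotence, which answers a question of Balmer in this setting. For categories with a model, the primes of moderate growth are exactly the kernels of multiplicative real-valued rank functions. By contrast, residue fields in the sense of Balmer's ICM address can fail to exist at such primes, in every positive characteristic.

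## 1. Introduction

A *tt-category* is an essentially small triangulated category with a symmetric monoidal structure that is exact in each variable. A *tt-functor* is exact and symmetric monoidal. Throughout, $\mathcal K$ is a rigid tt-category. It *has a model* if it is the homotopy category of a stably symmetric monoidal $\infty$-category.

### Previous results

Balmer proved that a tt-functor $F:\mathcal K\to\mathcal L$ which detects $\otimes$-nilpotence of morphisms is surjective on spectra. He asked whether the converse holds [B18, Theorem 1.3 and Question 1.5]. Informally, this asks whether a classification of thick ideals always implies a nilpotence theorem.

He then introduced the homological spectrum, which controls nilpotence, together with a surjection
$$\phi:\operatorname{Spc}^h(\mathcal K)\to\operatorname{Spc}(\mathcal K).$$
The assertion that $\phi$ is bijective became known as the *Nerves of Steel conjecture* [B20a, Remark 5.15]. Apart from verifications in particular families of examples, the following is known.

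* The conjecture is false in general, by Barthel–Hyslop–Ramzi [BHR]. Coulembier [C26] gave a second counterexample.
* Hyslop [H] proved it for **rational** categories with a model in which every object is killed by a Schur functor. He also constructed residue fields for these categories.
* The *monogenic* conjecture is the case $\mathcal K=\operatorname{Perf}(R)$ for an $\mathbb E_\infty$-ring $R$. The case of **finite height** is announced in [BHR, §1.1] as work in progress of Burklund and, separately, Chedalavada.

### New results

Let $\mathcal P$ be a prime of $\mathcal K$. At most one prime number is non-invertible in $\mathcal K/\mathcal P$. Indeed, for primes $p\ne q$ the object $\operatorname{cone}(p)\otimes\operatorname{cone}(q)$ is killed by $p^2$ and $q^2$, so it is zero. Let $p$ be the non-invertible prime, or $0$ if there is none. Put $\mathcal O=\mathbb Z_{(p)}$, with residue field $k$, so that $\mathcal O=k=\mathbb Q$ when $p=0$. The category $\mathcal K/\mathcal P$ is $\mathcal O$-linear.

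**Definition.** An object $x$ is *Schur-finite at $\mathcal P$* if, for some $n$, a non-zero idempotent of $\mathcal O[S_n]$ acts as zero on $x^{\otimes n}$ in $\mathcal K/\mathcal P$. The prime $\mathcal P$ is *moderate* if every object is Schur-finite at $\mathcal P$. A tt-category, rigid or not, is *moderate* if all its primes are.

**Theorem A.** *Exactly one homological prime lies over each moderate prime of $\mathcal K$. In particular, the Nerves of Steel conjecture holds for every moderate rigid tt-category.*

**Theorem B.** *Let $F:\mathcal K\to\mathcal L$ be a tt-functor, and suppose that $\mathcal K$ or $\mathcal L$ is moderate. Then $\operatorname{Spc}(F)$ is surjective if and only if $F$ detects $\otimes$-nilpotence of morphisms.*

Neither theorem needs a model or a noetherian hypothesis. Moderation can be checked without knowing the spectrum.

**Theorem C.**

1. *If $\mathcal K$ has a model, the objects that are Schur-finite at $\mathcal P$ form a thick subcategory. It is closed under $\otimes$ and contains all invertible objects.*
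2. *If $\mathcal K$ admits a conservative tt-functor to a moderate tt-category, then $\mathcal K$ is moderate.*
3. *If $\mathcal K$ and its tensor product are linear over a field, and $\dim\operatorname{End}(x^{\otimes n})<n!$ for one $n$, then $x$ is Schur-finite at every prime.*

The bound in (3) is sharp. Coulembier's counterexample is generated by an object $V$ and its dual, and $\dim\operatorname{End}(V^{\otimes n})=n!$ for all $n$ [C26].

**Corollary.** *The following categories are moderate, and so satisfy the Nerves of Steel conjecture:*

* (a) *$\operatorname{Perf}(R)$ for every $\mathbb E_\infty$-ring $R$;*
* (b) *every tt-category with a model that is generated, as a thick subcategory, by invertible objects, such as finite cellular motivic spectra or Tate motives with any coefficients;*
* (c) *perfect complexes on any quasi-compact algebraic stack;*
* (d) *dualizable $K(n)$-local spectra;*
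* (e) *compact modules over any commutative algebra in genuine $G$-spectra, for $G$ a compact Lie group;*
* (f) *$D^b(\mathcal C)$ for any symmetric tensor category $\mathcal C$ of moderate growth, and the stable category of any finite symmetric tensor category, in any characteristic.*

Part (a) is the monogenic conjecture.

There is also a consequence for big categories. Let $\mathcal T$ be rigidly-compactly generated, with $\mathcal T^c$ moderate and $\operatorname{Spc}(\mathcal T^c)$ weakly noetherian. By Theorem A and [BHSZ, Theorems D and E], $\mathcal T$ is stratified if and only if it is homologically stratified. Consequently, stratification descends to $\mathcal T$ along every weakly descendable family of functors.

Moderate primes have a numerical characterization. A *rank function* [CL] is an isomorphism-invariant function $d:\operatorname{Ob}\mathcal K\to\mathbb R_{\ge0}$ satisfying
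$$d(x\oplus y)=d(x)+d(y),\qquad d(\Sigma x)=d(x),$$
and $d(y)\le d(x)+d(z)$ for each exact triangle $x\to y\to z\to\Sigma x$. Call it *multiplicative* if $d(\mathbb 1)=1$ and $d(x\otimes y)=d(x)d(y)$. Its kernel is then a prime. The basic example is $\dim_{K(n)_*}K(n)_*X$ on finite spectra.

**Theorem D.** *The kernel of a multiplicative rank function is moderate. Conversely, suppose that $\mathcal K$ has a model and $\mathcal P$ is moderate. Then $\mathcal P$ is the kernel of a multiplicative rank function $d$ with the following property: a morphism $f:x\to y$ vanishes in the homological residue field over $\mathcal P$ if and only if*
$$d(\operatorname{cone}f)=d(x)+d(y).$$

Thus every commutative ring spectrum has numerical analogues of the Morava $K$-theories, which detect all primes and detect nilpotence.

One cannot in general replace these functions by residue fields. Following Balmer's ICM address [B10, §4.3], call a non-zero tt-category a *tt-field* if $x\otimes f=0$ implies $x=0$ or $f=0$. Balmer asked for residue functors to such fields. For the stronger notion of field in [BKS], non-existence is shown in [BHR]. We show that it also occurs for the original notion.

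**Theorem E.** *For every prime number $p$, there is a moderate rigid tt-category over $\overline{\mathbb F}_p$, with a model, having a prime that is not the kernel of any tt-functor to a tt-field.*

### Method

To an object $x$ we attach the set $\Phi(x)$ of simple modular representations of symmetric groups that occur in its tensor powers. Such sets have been studied for abelian tensor categories in [CEO, C24]. The key point here is that $\Phi(x)$ depends only on $\mathcal P$, yet can be computed in any homological residue field over $\mathcal P$. Two different residue fields produce an object with
$$\Phi(x)=\Phi(x\oplus\mathbb 1\oplus\Sigma\mathbb 1),$$
and such an object cannot be Schur-finite.

## 2. Separating homological primes

We use the following facts from [BKS, §2] and [B20a].

The category $\operatorname{mod}\mathcal K$ of finitely presented additive functors $\mathcal K^{op}\to\mathrm{Ab}$ is abelian. The Yoneda embedding $x\mapsto\hat x$ is the universal homological functor. Every object of $\operatorname{mod}\mathcal K$ is the image of $\hat f$ for some morphism $f$ of $\mathcal K$.

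The tensor product extends to a right exact one on $\operatorname{mod}\mathcal K$. It descends to the quotient $\mathcal A_{\mathcal S}$ by any Serre $\otimes$-ideal $\mathcal S$. The functor $h_{\mathcal S}:\mathcal K\to\mathcal A_{\mathcal S}$ is homological and symmetric monoidal. Each $h_{\mathcal S}(x)$ is dualizable, hence flat.

A *homological prime* is a maximal proper Serre $\otimes$-ideal $\mathcal B$, and $h_{\mathcal B}$ is its *homological residue field*. The map
$$\phi(\mathcal B)=\{x:h_{\mathcal B}(x)=0\}$$
is surjective onto $\operatorname{Spc}(\mathcal K)$ [B20a, Corollary 3.9]. A morphism killed by every $h_{\mathcal B}$ is $\otimes$-nilpotent [B20a, Theorem 1.1].

The three lemmas below are variants of arguments in [B20a, §3] and [B20b, Appendix A].

**Lemma 2.1.** *Let $\mathcal S$ be a Serre $\otimes$-ideal such that $\{x:\hat x\in\mathcal S\}$ is a prime $\mathcal P$. Then $\mathcal S$ is contained in a homological prime over $\mathcal P$.*

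*Proof.* By Zorn's lemma, choose a Serre $\otimes$-ideal $\mathcal B\supseteq\mathcal S$ maximal among those containing no $\hat x$ with $x\notin\mathcal P$. Write $h=h_{\mathcal B}$, and let $x\notin\mathcal P$.

The kernel of $h(x)\otimes-$ is a Serre $\otimes$-ideal of $\mathcal A_{\mathcal B}$. It contains no $h(y)$ with $y\notin\mathcal P$, so it is zero. The coevaluation $\mathbb 1\to h(x^\vee\otimes x)$ becomes split injective after tensoring with $h(x)$. It is therefore a monomorphism.

Any Serre $\otimes$-ideal strictly containing $\mathcal B$ contains some such $\hat x$, and hence contains $\mathbb 1$. ∎

**Lemma 2.2.** *Let $\mathcal B$ be a homological prime and $h=h_{\mathcal B}$.*

* (a) *If $W\neq0$ is a summand of some $h(x)$, and $M\ne0$, then $W\otimes M\ne0$.*
* (b) *If $y\xrightarrow{f}\mathbb 1\xrightarrow{g}x\to\Sigma y$ is exact and $h(f)\ne0$, then $h(g^{\otimes n})=0$ for some $n$.*

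*Proof.* (a) The kernel of the exact functor $W\otimes-$ is a proper Serre $\otimes$-ideal, so it is zero.

(b) Consider the objects $M$ such that $h(g)^{\otimes n}\otimes M=0$ for some $n$. This class is closed under quotients and under tensoring with any object. It is closed under subobjects because $h(x)$ is flat.

It is also closed under extensions. Suppose that the exponents $n$ and $m$ work for $M'\subseteq M$ and $M/M'$ respectively. Then $h(g)^{\otimes m}\otimes M$ lands in $h(x)^{\otimes m}\otimes M'$, so $m+n$ works for $M$.

This Serre $\otimes$-ideal contains $I=\operatorname{im}h(f)\neq0$, because the composite $I\to h(x)\otimes I\hookrightarrow h(x)$ is the restriction of $h(g)$ to $I$. It therefore contains $\mathbb 1$. ∎

**Lemma 2.3.** *For distinct homological primes $\mathcal B_1,\mathcal B_2$, there is an exact triangle*
$$y\xrightarrow{f}\mathbb 1\xrightarrow{g}x\to\Sigma y$$
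*with $h_{\mathcal B_1}(f)=0$ and $h_{\mathcal B_2}(g)=0$.*

*Proof.* Write $h_i=h_{\mathcal B_i}$. Since $\mathcal B_1\not\subseteq\mathcal B_2$, some morphism $a\to b$ is killed by $h_1$ and not by $h_2$. The same holds for its mate $f_0:b^\vee\otimes a\to\mathbb 1$.

Let $g_0:\mathbb 1\to\operatorname{cone}(f_0)$ be the canonical map. Then $h_1(g_0)$ is a monomorphism, and by flatness so are its tensor powers. By Lemma 2.2(b), $h_2(g_0^{\otimes n})=0$ for some $n$. Take $g=g_0^{\otimes n}$ and let $f$ be its fibre. ∎

## 3. The invariant $\Phi$

### Representations

Let $G$ be a finite product of symmetric groups. Every field is a splitting field for $G$ [J].

Idempotents lift from $k[G]$ to $\mathcal O[G]$. For $p>0$, first lift to $\mathbb Z_p[G]$. Since $\mathbb Q[G]$ is a product of matrix algebras over $\mathbb Q$, the lift is a $p$-adic limit of idempotents in $\mathbb Q[G]$. A sufficiently close one lies in $\mathcal O[G]$ and has the same reduction.

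Thus every simple $k[G]$-module $D$ has a projective cover $Q_D=\mathcal O[G]e_D$, for an idempotent $e_D$. Every finitely generated projective module decomposes as
$$Q\cong\bigoplus_DQ_D^{\oplus\dim\operatorname{Hom}_G(Q,D)}.$$
For a product of two such groups, we may take $e_{D\boxtimes D'}=e_D\otimes e_{D'}$.

Let $M$ be an object with $G$-action in an $\mathcal O$-linear abelian category. Put
$$c(M)=\{D:e_DM\ne0\}.$$
For a finite-dimensional $k[G]$-module, this is its set of composition factors. The following rules hold.

* **(R1)** If $M'\subseteq M$ is $G$-stable, then $c(M)=c(M')\cup c(M/M')$.
* **(R2)** An idempotent of $\mathcal O[G]$ kills $M$ if and only if it kills every $D\in c(M)$.
* **(R3)** If $H\le G$ is a Young subgroup and $N$ is an $H$-object, then $c(\operatorname{Ind}_H^GN)=\bigcup_{D\in c(N)}c(\operatorname{Ind}_H^GD)$.
* **(R4)** Forgetting the action, $M\cong\bigoplus_D(e_DM)^{\oplus\dim D}$.

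Rule (R1) is exactness of $M\mapsto e_DM$. For the others, use the object $\operatorname{Hom}_G(Q,M)$, which is additive in the projective $Q$ and equals $eM$ when $Q=\mathcal O[G]e$. By the decomposition of $Q$, it vanishes exactly when $\operatorname{Hom}_G(Q,D)=0$ for all $D\in c(M)$. This gives (R2), and Frobenius reciprocity gives (R3). Taking $Q=\mathcal O[G]$ gives (R4).

### Definition and properties

Fix a prime $\mathcal P$. Let $\Phi_n(x)$ be the set of simple $k[S_n]$-modules $D$ such that $e_D$ acts by a non-zero map on $x^{\otimes n}$ in $\mathcal K/\mathcal P$. Put $\Phi(x)=\coprod_{n\ge0}\Phi_n(x)$.

An idempotent $e$ acts as zero exactly when $1-e$ acts invertibly. So conservative additive functors detect the vanishing of idempotents. This has two consequences.

First, for **every** homological prime $\mathcal B$ over $\mathcal P$, the induced functor $\mathcal K/\mathcal P\to\mathcal A_{\mathcal B}$ is conservative. Hence
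$$\Phi_n(x)=c\big(h_{\mathcal B}(x)^{\otimes n}\big).\tag{1}$$
By (R2), $x$ is Schur-finite at $\mathcal P$ exactly when $\Phi(x)$ omits some simple module.

Second, let $F:\mathcal K\to\mathcal L$ be a tt-functor and $\mathcal P=F^{-1}(\mathcal Q)$. Then $\mathcal K/\mathcal P\to\mathcal L/\mathcal Q$ is conservative. So the two primes have the same $p$, and
$$x\text{ is Schur-finite at }\mathcal P\iff F(x)\text{ is Schur-finite at }\mathcal Q.\tag{2}$$

Write $x\preceq y$ if $\Phi(x)\subseteq\Phi(y)$, and $x\sim y$ if $\Phi(x)=\Phi(y)$. These relations depend only on $\mathcal P$.

**Lemma 3.1.**

* (a) *The relation $\preceq$ is preserved by adding or tensoring with any object. Also $x\preceq x\oplus y$.*
* (b) *Let $x\to y\to z\xrightarrow{\delta}\Sigma x$ be exact. If $h_{\mathcal B}(\delta)=0$ for some $\mathcal B$ over $\mathcal P$, then $y\sim x\oplus z$.*
* (c) *If $x\oplus\mathbb 1\preceq x$, then $x$ is not Schur-finite at $\mathcal P$.*
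* (d) *If $\mathcal K$ has a model, then $y\preceq x\oplus z$ for every exact triangle $x\to y\to z\to\Sigma x$.*

*Proof.* (a) Choose $\mathcal B$ over $\mathcal P$ and write $h=h_{\mathcal B}$. By Lemma 2.2(a), for the group $S_a\times S_b$ we have
$$c\big(h(x)^{\otimes a}\otimes h(y)^{\otimes b}\big)=\{D\boxtimes D':D\in\Phi_a(x),\ D'\in\Phi_b(y)\}.$$
Expand $h(x\oplus y)^{\otimes n}$ and apply (R3). This shows that $\Phi_n(x\oplus y)$ consists of the composition factors of the modules
$$\operatorname{Ind}_{S_a\times S_b}^{S_n}(D\boxtimes D'),\qquad a+b=n,\quad D\in\Phi_a(x),\quad D'\in\Phi_b(y).$$
Next apply (R2) to idempotents coming from the diagonal $S_n\le S_n\times S_n$. This shows that $\Phi_n(x\otimes y)$ consists of the composition factors of $D\otimes D'$, for $D\in\Phi_n(x)$ and $D'\in\Phi_n(y)$. These two descriptions imply (a).

(b) With $h=h_{\mathcal B}$, the sequence $0\to h(x)\to h(y)\to h(z)\to0$ is exact and its terms are flat. The tensor power filtration on $h(y)^{\otimes n}$ is $S_n$-stable. By flatness, its associated graded is $(h(x)\oplus h(z))^{\otimes n}$, equivariantly. Apply (R1) and (1).

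(c) By (a) and induction, $\mathbb 1^{\oplus n}\preceq x\oplus\mathbb 1^{\oplus n}\preceq x$ for all $n$. The object $(\mathbb 1^{\oplus n})^{\otimes n}$ has $\operatorname{Ind}_1^{S_n}\mathbb 1$ as an equivariant summand. So $\Phi_n(x)$ contains every simple module.

(d) This adapts the usual rational argument; see [H, §3]. Finitely filtered objects of the model form a stably symmetric monoidal $\infty$-category under Day convolution. The underlying object and the total associated graded are exact symmetric monoidal functors. View $y$ as a filtered object $\tilde y$ with graded pieces $x$ and $z$.

Let $D\notin\Phi_n(x\oplus z)$. Choose an integer $r$, invertible in $\mathcal O$, such that $a=r(1-e_D)$ lies in $\mathbb Z[S_n]$. Let $C$ be the cone of $a$ acting on $\tilde y^{\otimes n}$.

The total associated graded of $C$ is the cone of $a$ on $(x\oplus z)^{\otimes n}$, which lies in $\mathcal P$. Since the filtration is finite, the underlying object of $C$ also lies in $\mathcal P$. Thus $a$ is invertible on $y^{\otimes n}$ in $\mathcal K/\mathcal P$, and $D\notin\Phi_n(y)$. ∎

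## 4. Proofs of Theorems A and B

**Proof of Theorem A.** The fibre over $\mathcal P$ is non-empty. Suppose it contains distinct homological primes $\mathcal B_1$ and $\mathcal B_2$. Take the triangle of Lemma 2.3 and rotate it to obtain
$$\mathbb 1\to x\to\Sigma y\xrightarrow{-\Sigma f}\Sigma\mathbb 1,
\qquad
x\to\Sigma y\to\Sigma\mathbb 1\xrightarrow{-\Sigma g}\Sigma x.$$
Apply Lemma 3.1(b) to the first triangle using $\mathcal B_1$, and to the second using $\mathcal B_2$. We get
$$x\sim\mathbb 1\oplus\Sigma y,\qquad \Sigma y\sim x\oplus\Sigma\mathbb 1.$$
By Lemma 3.1(a),
$$x\oplus\mathbb 1\preceq x\oplus\mathbb 1\oplus\Sigma\mathbb 1\sim x.$$
By Lemma 3.1(c), $\mathcal P$ is not moderate. ∎

**Proof of Theorem B.** Detection of nilpotence implies surjectivity by [B18, Theorem 1.3].

Conversely, suppose that $\operatorname{Spc}(F)$ is surjective. By (2), $\mathcal K$ is moderate under either hypothesis. Let $F(f)=0$ and let $\mathcal B$ be a homological prime. It suffices to show that $h_{\mathcal B}(f)=0$.

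Choose $\mathcal Q\in\operatorname{Spc}(\mathcal L)$ over $\mathcal P=\phi(\mathcal B)$. The homological functor $\mathcal K\to\operatorname{mod}(\mathcal L/\mathcal Q)$ extends to an exact functor on $\operatorname{mod}\mathcal K$. Let $\mathcal S$ be the kernel of the extension. Then $\operatorname{im}\hat u\in\mathcal S$ exactly when $F(u)=0$ in $\mathcal L/\mathcal Q$.

Since $\hat x\otimes\operatorname{im}\hat u=\operatorname{im}\widehat{x\otimes u}$, and every module is a quotient of a representable one, $\mathcal S$ is a Serre $\otimes$-ideal. Its representable objects are those coming from $\mathcal P$. By Lemma 2.1, it is contained in a homological prime over $\mathcal P$. By Theorem A, that prime is $\mathcal B$. Hence $\operatorname{im}\hat f\in\mathcal B$. ∎

The same proof shows that, for moderate $\mathcal K$, any family of tt-functors that is jointly surjective on spectra jointly detects nilpotence.

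## 5. Which categories are moderate

The partitions in the next lemma are those of J. Smith's construction in the periodicity theorem [R, Appendix C].

**Lemma 5.1.** *For every $C>0$, there are $n$ and a simple $k[S_n]$-module of dimension greater than $C^n$.*

*Proof.* Suppose $p>0$. Take
$$\lambda=\big((p-1)r,(p-1)(r-1),\dots,p-1\big),\qquad n=(p-1)r(r+1)/2.$$
Its hook lengths have the form $pj+s$ with $0\le j<r$ and $1\le s\le p-1$. None is divisible by $p$, so the Specht module $S^\lambda$ has defect zero and remains simple modulo $p$. By the hook formula, its dimension is at least $n!/(pr)^n$. The $n$-th root of this number tends to infinity with $r$.

In characteristic zero, use the partitions for $p=2$. ∎

Let $\Psi_n(N)$ be the set of composition factors of $(k^{N|N})^{\otimes n}$, where $S_n$ acts with the Koszul sign rule. Put $\Psi(N)=\coprod_n\Psi_n(N)$. Statements related to the next one, for abelian tensor categories, appear in [CEO, §4].

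**Proposition 5.2.** *An object $x$ is Schur-finite at $\mathcal P$ if and only if $\Phi(x)\subseteq\Psi(N)$ for some $N$.*

*Proof.* Modules in $\Psi_n(N)$ have dimension at most $(2N)^n$. So Lemma 5.1 gives one direction.

Conversely, let a non-zero idempotent $e\in\mathcal O[S_m]$ kill $x^{\otimes m}$ in $\mathcal K/\mathcal P$. By (R2), it kills every $D\in\Phi_n(x)$ with $n\ge m$. The branching rule gives the following fact.

(∗) If $\lambda$ contains the $m\times m$ square, then $S^\lambda_{\mathbb Q}$ contains every irreducible representation of $S_m$. Hence no non-zero element of $\mathbb Q[S_m]$ kills it.

Suppose $p=0$. By (∗), no partition occurring in $\Phi(x)$ contains that square. The Berele–Regev hook theorem [BR] says that $S^\lambda\in\Psi(m)$ exactly when $\lambda_{m+1}\le m$. Thus $\Phi(x)\subseteq\Psi(m)$.

Suppose now that $p>0$. Choose a power $q>m$ of $p$. Let $\mu$ be the rectangle with $m$ rows of length $q-1$, and put $r=m(q-1)$.

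*Claim: the two-sided ideal generated by the reduction of $e$ in $k[S_r]$ contains $\alpha_r=\sum_{w\in S_r}\operatorname{sgn}(w)w$.*

Let $e'$ be the sign twist of $e$, and let $J$ be the ideal generated by its reduction. We must show that $\nu=\sum_{w\in S_r}w$ lies in $J$.

By [J, Theorem 24.4], $S^\mu_k$ has a trivial submodule if, for every $i$, the number $\mu_i+1$ is divisible by the least power of $p$ exceeding $\mu_{i+1}$. Our rectangle satisfies this condition. By Brauer reciprocity, $S^\mu_{\mathbb Q}$ therefore occurs in $\mathbb Q\otimes Q_{\rm triv}$.

By (∗), $e'Q_{\rm triv}\neq0$. This is an $\mathcal O$-summand of $Q_{\rm triv}$, so $e'$ also acts by a non-zero map on $L=k\otimes Q_{\rm triv}$. View $L$ as a left ideal of $k[S_r]$. Its socle is simple and trivial, hence spanned by $\nu$. Since $0\ne JL\subseteq J\cap L$, we get $\nu\in J$. This proves the claim.

Now let $D^\lambda\in\Phi_n(x)$, where $\lambda$ is $p$-regular. For a $\lambda$-tableau $t$, let $\kappa_t$ be the column antisymmetrizer and $v_t$ the polytabloid. We have $\kappa_tu=\langle u,v_t\rangle v_t$ for $u\in S^\lambda$ [J, §4]. The module $D^\lambda\neq0$ is the quotient of $S^\lambda$ by the radical of this form, and $v_t$ generates it. Hence $\kappa_tD^\lambda\ne0$.

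If $\lambda$ had at least $r$ rows, then $\kappa_t$ would be a multiple of a conjugate of $\alpha_r$. By the claim, it would kill $D^\lambda$. So $\lambda$ has fewer than $r$ rows. The permutation module $M^\lambda$ is therefore a summand of $(k^r)^{\otimes n}$, and $D^\lambda\in\Psi_n(r)$. ∎

**Proof of Theorem C.** (1) Suppose $\Phi(x)\subseteq\Psi(N)$ and $\Phi(y)\subseteq\Psi(N')$. The formulas in the proof of Lemma 3.1(a) give
$$\Phi(x\oplus y)\subseteq\Psi(N+N'),\qquad \Phi(x\otimes y)\subseteq\Psi(2NN').$$
So Schur-finiteness is preserved by sums and tensor products. It clearly passes to summands.

If $x$ is invertible, then $\operatorname{End}(x^{\otimes n})$ is commutative. When $\dim D\ge2$, the idempotent $e_D$ is equivalent to an idempotent orthogonal to it, so its image in any commutative ring is zero. Thus invertible objects are Schur-finite. Tensoring with $\Sigma^{\pm1}\mathbb 1$ gives closure under shifts, and Lemma 3.1(d) gives closure under extensions.

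(2) Every prime $\mathcal P$ contains a minimal prime $\mathcal P_0$, which is a closed point. A conservative tt-functor is surjective on closed points [B18, Theorem 1.2]. So $\mathcal P_0$ is moderate, by equivalence (2) of §3. Its coefficient ring $\mathcal O$ is contained in that of $\mathcal P$. An idempotent acting as zero in $\mathcal K/\mathcal P_0$ also acts as zero in $\mathcal K/\mathcal P$, so $\mathcal P$ is moderate.

(3) Let $k'$ be the ground field. Its prime field is $k$, whatever the prime $\mathcal P$. Let $J_n$ be the kernel of $k'[S_n]\to\operatorname{End}(x^{\otimes n})$. The union of the $J_n$ is a non-zero ideal in the group algebra of the finitary symmetric group. By Formanek [F], this algebra has zero Jacobson radical over every field. So the union is not a nil ideal, and some $J_n$ is not contained in $\operatorname{rad}k'[S_n]$.

The image of this $J_n$ in the semisimple quotient contains the matrix factor of some simple module $k'\otimes_kD$. Modulo $J_n$, the element $e_D$ is then both idempotent and nilpotent. Hence $e_D$ kills $x^{\otimes n}$. ∎

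**Proof of the Corollary.** Parts (a) and (b) follow from Theorem C(1).

For (c), apply C(2) to pullback along a smooth cover by an affine scheme. For (d), apply it to the conservative functor $L_{K(n)}(E_n\otimes-)$, which takes dualizable objects to $\operatorname{Perf}(E_n)$; see [HS, Theorem 8.6].

For (e), every prime of finite $G$-spectra is pulled back from finite spectra along a geometric fixed point functor [BGH]. So finite $G$-spectra are moderate. Their images generate the compact modules, and C(1) applies.

For (f), moderate growth of $\mathcal C$ means that lengths of tensor powers grow at most exponentially. For $X\in\mathcal C$,
$$\dim\operatorname{End}(X^{\otimes n})\le\operatorname{length}\big((X^\vee\otimes X)^{\otimes n}\big).$$
So C(3) and C(1) apply to $D^b(\mathcal C)$. Finite tensor categories have moderate growth, and their stable categories are Verdier quotients of $D^b(\mathcal C)$. Moderation passes to such quotients by equivalence (2) of §3. ∎

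## 6. Multiplicative rank functions

We need two published results.

**Extension to modules** [CGMZ]. A rank function $d$ extends to a function $\rho:\operatorname{mod}\mathcal K\to\mathbb R_{\ge0}$ that is additive on short exact sequences. For $f:x\to y$, it is given by
$$\rho(\operatorname{im}\hat f)=\tfrac12\big(d(x)+d(y)-d(\operatorname{cone}f)\big).\tag{3}$$

If $d$ is multiplicative, (3) gives $\rho(M\otimes\hat x)=\rho(M)d(x)$. So $\ker\rho$ is a proper Serre $\otimes$-ideal.

**Strassen's spectral theorem** ([S]; see [Z, Chapter 2]). Let $T\supseteq\mathbb N$ be a commutative semiring with a preorder that is compatible with addition and multiplication and restricts to the usual order on $\mathbb N$. Suppose that for all $a,b\in T$ with $b\ne0$, there is $N\in\mathbb N$ with $a\le Nb$. Then there is a monotone semiring homomorphism $T\to\mathbb R_{\ge0}$.

**Proof of Theorem D.** Let $d$ be multiplicative with kernel $\mathcal P$. Put $\mathcal S=\ker\rho$ and $h=h_{\mathcal S}$. The function $\rho$ descends to $\mathcal A_{\mathcal S}$ and is positive on its non-zero objects. The functor $\mathcal K/\mathcal P\to\mathcal A_{\mathcal S}$ is conservative.

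Let $D\in\Phi_n(x)$. Put $M=h(x)^{\otimes n}$ and $W=e_DM$, so that $W\ne0$. The object $W$ is dualizable, so it is a summand of $W\otimes W\otimes W^\vee$. Its dual is a summand of $M^\vee$. By (R4), $W^{\oplus\dim D}$ is a summand of $M$. Therefore
$$(\dim D)\,\rho(W)\le\rho(W\otimes M\otimes M^\vee)=\rho(W)\big(d(x)d(x^\vee)\big)^n.$$
Cancel $\rho(W)$ and apply Lemma 5.1. It follows that $x$ is Schur-finite at $\mathcal P$.

Conversely, suppose that $\mathcal K$ has a model and $\mathcal P$ is moderate. Let $\mathcal B$ be the homological prime over $\mathcal P$. The symmetry of $\Sigma\mathbb 1\otimes\Sigma\mathbb 1$ is $-1$. Hence $\Sigma^2\mathbb 1\sim\mathbb 1$, and the object $s=\mathbb 1\oplus\Sigma\mathbb 1$ satisfies $\Phi(s^{\oplus N})=\Psi(N)$.

Define $x\le y$ to mean $s\otimes x\preceq s\otimes y$, and write $\approx$ for the associated equivalence. Lemma 3.1 and Proposition 5.2 give the following properties.

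* The preorder is compatible with $\oplus$ and $\otimes$, and $0\le x$ for all $x$.
* We have $\Sigma x\approx x$, because $\Sigma s\sim s$.
* For an exact triangle $x\to y\to z\xrightarrow{\delta}\Sigma x$, we have $y\le x\oplus z$. If $h_{\mathcal B}(\delta)=0$, then $y\approx x\oplus z$.
* Every $x$ satisfies $x\le s^{\oplus N}\approx\mathbb 1^{\oplus2N}$ for some $N$.
* If $\mathbb 1^{\oplus n}\le\mathbb 1^{\oplus m}$, then $n\le m$. Otherwise $s^{\oplus m}\oplus\mathbb 1\preceq s^{\oplus m}$, contradicting Lemma 3.1(c).

Let $T$ be the semiring consisting of $0$ and the isomorphism classes of objects $\mathbb 1\oplus x$. Each non-zero element lies between $1$ and some natural number. Strassen's theorem therefore gives a monotone homomorphism $d_0:T\to\mathbb R_{\ge0}$. Set
$$d(x)=d_0(\mathbb 1\oplus x)-1.$$
This function is additive and monotone, and $d(\mathbb 1)=1$. Expanding $(\mathbb 1\oplus x)\otimes(\mathbb 1\oplus y)$ shows that it is multiplicative. The properties above show that it is a rank function.

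If $f:x\to y$ satisfies $h_{\mathcal B}(f)=0$, then $\operatorname{cone}f\approx y\oplus\Sigma x$. By (3), $\mathcal B\subseteq\ker\rho$. Maximality gives $\mathcal B=\ker\rho$. Hence $d$ has kernel $\mathcal P$, and (3) gives the assertion about morphisms. ∎

Irrational values cannot be avoided, even for ring spectra. In $\operatorname{Perf}(\mathbb F_5^{tC_5})\simeq\operatorname{stmod}(\mathbb F_5C_5)$, the two-dimensional indecomposable module satisfies $x\otimes x\cong\mathbb 1\oplus\Sigma x$. So $d(x)=(1+\sqrt5)/2$.

## 7. Residue fields need not exist

**Proof of Theorem E.** Let $\mathcal C=\mathrm{Ver}_{p^2}$ be the finite symmetric tensor category of Benson–Etingof–Ostrik over $\overline{\mathbb F}_p$. It is not Frobenius exact [BEO, §4.9]. By [C20, Theorem C], this means that there is a monomorphism $u:\mathbb 1\to V$ for which the composite
$$\mathbb 1\xrightarrow{u^{\otimes p}}V^{\otimes p}\to\operatorname{Sym}^pV$$
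is zero. Equivalently, $u^{\otimes p}$ factors through the image of
$$\theta=(1-w)_{w\in S_p}:\ \bigoplus_{w\in S_p}V^{\otimes p}\longrightarrow V^{\otimes p}.$$

The category $\mathcal K=D^b(\mathcal C)$ is rigid, has a model, and is moderate by the Corollary. Tensor products of non-zero objects of $\mathcal C$ are non-zero. By the Künneth formula, $0$ is therefore a prime of $\mathcal K$.

Suppose that $F:\mathcal K\to\mathcal F$ is a tt-functor to a tt-field, with kernel $0$. Choose a non-zero projective object $Q\in\mathcal C$. Tensoring with $Q$ splits every short exact sequence in $\mathcal C$. So the connecting morphism $\delta$ of any such sequence satisfies $Q\otimes\delta=0$. Since $F(Q)\ne0$ and $\mathcal F$ is a tt-field, $F(\delta)=0$. Thus $F$ sends monomorphisms and epimorphisms of $\mathcal C$ to split ones.

In particular, $F(u)$ has a retraction $r:F(V)\to\mathbb 1$. The epimorphism onto $\operatorname{im}\theta$ also splits after applying $F$, so $F(u)^{\otimes p}$ factors through $F(\theta)$. The morphism $r^{\otimes p}$ is invariant under permutations, so $r^{\otimes p}\circ F(\theta)=0$. Therefore
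$$\mathrm{id}_{\mathbb 1}=r^{\otimes p}\circ F(u)^{\otimes p}=0,$$
which contradicts $\mathcal F\ne0$. ∎

## References

* [B10] P. Balmer, *Tensor triangular geometry*, Proc. ICM 2010, vol. II.
* [B18] P. Balmer, *On the surjectivity of the map of spectra associated to a tensor-triangulated functor*, Bull. London Math. Soc. 50 (2018).
* [B20a] P. Balmer, *Nilpotence theorems via homological residue fields*, Tunisian J. Math. 2 (2020).
* [B20b] P. Balmer, *Homological support of big objects in tensor-triangulated categories*, J. Éc. polytech. Math. 7 (2020).
* [BKS] P. Balmer, H. Krause, G. Stevenson, *Tensor-triangular fields: ruminations*, Selecta Math. 25 (2019).
* [BGH] T. Barthel, J. Greenlees, M. Hausmann, *On the Balmer spectrum for compact Lie groups*, Compos. Math. 156 (2020).
* [BHSZ] T. Barthel, D. Heard, B. Sanders, C. Zou, *Homological stratification and descent*, arXiv:2412.13956.
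* [BHR] T. Barthel, L. Hyslop, M. Ramzi, *Geometric points in tensor triangular geometry*, arXiv:2603.25664.
* [BEO] D. Benson, P. Etingof, V. Ostrik, *New incompressible symmetric tensor categories in positive characteristic*, Duke Math. J. 172 (2023); arXiv:2003.10499.
* [BR] A. Berele, A. Regev, *Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras*, Adv. Math. 64 (1987).
* [CL] J. Chuang, A. Lazarev, *Rank functions on triangulated categories*, J. reine angew. Math. 781 (2021).
* [CGMZ] T. Conde, M. Gorsky, F. Marks, A. Zvonareva, *A functorial approach to rank functions on triangulated categories*, J. reine angew. Math. 811 (2024).
* [C20] K. Coulembier, *Tannakian categories in positive characteristic*, Duke Math. J. 169 (2020).
* [C24] K. Coulembier, *Inductive systems of the symmetric group, polynomial functors and tensor categories*, arXiv:2406.00892.
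* [C26] K. Coulembier, *Another counterexample to the Nerves of Steel Conjecture*, arXiv:2609.03489.
* [CEO] K. Coulembier, P. Etingof, V. Ostrik, *On Frobenius exact symmetric tensor categories*, with an appendix by A. Kleshchev, Ann. of Math. 197 (2023).
* [F] E. Formanek, *A problem of Passman on semisimplicity*, Bull. London Math. Soc. 4 (1972).
* [HS] M. Hovey, N. Strickland, *Morava K-theories and localisation*, Mem. Amer. Math. Soc. 139 (1999).
* [H] L. Hyslop, *A nilpotence theorem for rational rigid 2-rings of moderate growth*, arXiv:2605.24637.
* [J] G. James, *The representation theory of the symmetric groups*, Lecture Notes in Math. 682 (1978).
* [R] D. Ravenel, *Nilpotence and periodicity in stable homotopy theory*, Ann. of Math. Stud. 128 (1992).
* [S] V. Strassen, *The asymptotic spectrum of tensors*, J. reine angew. Math. 384 (1988).
* [Z] J. Zuiddam, *Algebraic complexity, asymptotic spectra and entanglement polytopes*, PhD thesis, University of Amsterdam (2018).
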